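\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\Lambda^{O(1)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Power-law decay of critical clusters]{Power-Law Decay of Critical Clusters on Transitive Graphs of Superquadratic Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Critical bond percolation is now known to have no infinite cluster on any transitive graph with $p_c<1$, and critical clusters are expected to obey power laws. Power-law upper bounds have been proved for graphs of exponential growth and, very recently, for the standard lattices $\mathbb{Z}^d$. We prove that $\PP_{p_c}(|K(o)|\ge n)\le Cn^{-c}$ on every transitive graph that grows faster than quadratically. This includes all Cayley graphs of the Heisenberg group and of all groups of intermediate growth. It follows that critical connection probabilities decay polynomially, that the percolation probability is H\"older continuous at $p_c$, and that the expected cluster size diverges at most polynomially.
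\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

\subsection{Introduction}

Our subject is the quantitative form of a conjecture of Benjamini and Schramm \cite{BS}.

\begin{conjecture}\label{conj}
On a transitive graph with $p_c<1$, all clusters of critical percolation are almost surely finite.
\end{conjecture}

For thirty years this was attacked one class of graphs at a time. Benjamini, Lyons, Peres and Schramm \cite{BLPS} settled the unimodular non-amenable case. Peres, Pete and Scolnicov \cite{PPS} treated decorated trees and the non-unimodular Diestel-Leader graphs, and also obtained a rate of decay for connection probabilities. Their method stopped at the amenable lamplighter graphs. Hutchcroft then covered all graphs of exponential growth, with a power-law bound on the cluster volume \cite{Hloc,Hnon}. Hermon and Hutchcroft \cite{HH} proved the conjecture for certain groups of intermediate growth.

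In 2026 the conjecture was proved for bond percolation, first on $\mathbb{Z}^d$ \cite{Led}, through the reduction of Kozma and Nitzan \cite{KN}, and then in general \cite{OAI1}. Wu and Yang \cite{WY} found a short proof for $\mathbb{Z}^d$ with $d\ge3$. None of these arguments gives a power law. Feng \cite{Feng} has since proved one for nearest-neighbour percolation on $\mathbb{Z}^d$, by a renormalization based on the faces of the cube, and reports a similar claim by Demin. We know of no earlier power law for the Heisenberg group, for $\mathbb{Z}^3$ with an arbitrary generating set, or for any group of intermediate growth.

Write $K(o)$ for the cluster of a vertex $o$, and $B_r$ for the ball of radius $r$. A graph has \emph{superquadratic growth} if $\sup_r|B_r|/r^2=\infty$.

\begin{theorem}\label{thm:main}
Let $G$ be a connected, locally finite transitive graph of superquadratic growth. There are $c>0$ and $C<\infty$ such that Bernoulli bond percolation on $G$ satisfies
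\[
\PP_{p_c}(|K(o)|\ge n)\le Cn^{-c}\qquad\text{for all }n\ge1 .
\]
\end{theorem}

\begin{corollary}\label{cor}
On every such graph there are $c>0$ and $C<\infty$ such that
\begin{enumerate}
\item $\PP_{p_c}(o\text{ is connected to distance }r)\le Cr^{-c}$, and so $\PP_{p_c}(x\lra y)\le C\dist(x,y)^{-c}$;
\item $\PP_p(|K(o)|=\infty)\le C(p-p_c)^c$ for $p>p_c$;
\item $\EE_p|K(o)|\le C(p_c-p)^{-C}$ for $p<p_c$.
\end{enumerate}
\end{corollary}

The only transitive graphs with $p_c<1$ left out are those of quadratic growth, which are quasi-isometric to $\mathbb{Z}^2$. The proof does not use Conjecture \ref{conj} or the Kozma-Nitzan inequality.

\subsection{Background: unimodularity, growth, and green clusters}

For non-amenable graphs, Theorem \ref{thm:main} is already known: see \cite[Theorem 1.2]{Hloc} in the unimodular case and \cite[Theorem 1.6]{Hnon} otherwise. So from now on $G=(V,E)$ is amenable, of degree $\Delta$ and of superquadratic growth. Then $p_c<1$ by \cite{DGRSY}. The letters $c,C$ denote positive constants depending only on $G$.

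The group $\Gamma=\operatorname{Aut}G$ is unimodular \cite{SW}. We write $|W|$ for the Haar measure of $W\subset\Gamma$, normalized so that $|\{\gamma:\gamma u=v\}|=1$ for all $u,v\in V$. It is invariant under inversion. Let $\Sigma=\{\gamma:\dist(o,\gamma o)\le1\}$.

\begin{lemma}\label{lem:growth}
Every compact open symmetric set $W\supset\Sigma$ satisfies $|W^r|\ge cr^3|W|$ for all $r\ge1$.
\end{lemma}

\begin{proof}
We use two theorems of Tessera and Tointon, in which $r_0$ and $c_0$ are universal. A transitive graph with $|B_r|\le r^3|B_1|$ for some $r\ge r_0$ has polynomial growth \cite{TT1}. A group with a finite symmetric generating set $A\ni1$ such that $|A^r|\le c_0r^3|A|$ for some $r$ has at most quadratic growth \cite{TT2}.

Let $\Gamma_o$ be the stabilizer of $o$. The set $W'=\Gamma_oW\Gamma_o\subset W^3$ defines a transitive graph on $V$ that is quasi-isometric to $G$ and has balls of volume $|(W')^r|$. If $G$ does not have polynomial growth, apply the first theorem to this graph.

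Otherwise, by Trofimov \cite{Tr}, $\Gamma$ has a compact open normal subgroup $H$ such that $\Gamma/H$ is finitely generated and has the growth degree of $G$. Apply the second theorem to the image of $W$ in $\Gamma/H$, noting that $H\subset\Sigma^C$.
\end{proof}

Fix $p\in[p_c/2,p_c)$. All clusters of the configuration $\omega$ are then finite, and no constant will depend on $p$. For $A\subset V$, let $K(A)$ be the union of the clusters meeting $A$, and $E(A)$ the set of edges with an endpoint in $A$. For real $r>0$, put
\[
U_r=\{v:|K(v)|\ge r\},\qquad \theta_r=\PP(o\in U_r).
\]
We use the Harris and BK inequalities freely; see \cite{Gr}.

Give the vertices independent exponential labels of mean $1$, and let the \emph{ghost set} $\GG_t$ consist of those with label at most $1/t$. A cluster is \emph{$t$-green} if it meets $\GG_t$. For finite $A,B\subset V$, let $D_t(A,B)$ be the event that there are two distinct $t$-green clusters, one meeting $A$ and the other meeting $B$. Set
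\[
q_t(A)=\PP(A\lra\GG_t),\qquad h_t(A,B)=\PP(D_t(A,B)).
\]
Both quantities decrease in $t$. Our main external tool is the following.

\begin{theorem}[{Wu and Yang \cite[(3.1)]{WY}}]\label{thm:WY}
For finite $A,B,S\subset V$,
\[
\PP(D_t(A,B),\,S\nlra\GG_t)\le(1-q_t(S))^{1/3}\,h_t(A,B).
\]
This remains true if finitely many edges are fixed to be open or closed.
\end{theorem}

Wu and Yang prove this on every finite graph with independent edges, with ``having at least $N$ vertices'' in place of ``green''. To get our version, attach a long open path to each vertex by an edge of probability $1-e^{-1/t}$, and exhaust $G$ by finite graphs.

A green cluster meeting $S$ differs from at least one of any two distinct clusters. Hence, as in \cite{WY},
\begin{equation}\label{eq:tri}
h_t(A,B)\le\frac{h_t(A,S)+h_t(S,B)}{1-(1-q_t(S))^{1/3}}\le\frac{3}{q_t(S)}\bigl(h_t(A,S)+h_t(S,B)\bigr).
\end{equation}

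\subsection{The general strategy}

If $\theta_r$ does not decay polynomially, it has a long plateau, from some scale $m$ to a much larger scale $n$. We show that such a plateau cannot end, which is absurd for $p<p_c$.

The last step follows \cite{WY}. Suppose that a set $S$ is very likely to be green, while $h_n(S,\gamma S)$ is about $\sqrt{m/n}$ for all $\gamma$ in a set $W$ of measure about $m/\theta_n$. Then \eqref{eq:tri} keeps $h_n(S,\gamma S)$ small on $W^r$, for $r$ nearly $\sqrt{n/m}$. By Lemma \ref{lem:growth}, this region is too large for a cluster of size about $n$ to fill.

The difficulty is to find $S$. In \cite{WY} it is a box, at a cost exponential in its volume. We can afford only a small power of $n/m$, however small $\theta_n$ may be.

Section \ref{sec:expl} shows that deleting a cluster of size about $m$ rarely splits a much larger cluster, and that such a cluster can be found inside $\omega$ in a monotone way. Section \ref{sec:seeds} uses this to build sparse sets, called seeds, recursively across scales. A seed may be green with only small probability, and then iterating \eqref{eq:tri} is too costly. Section \ref{sec:chains} replaces it by a chaining argument that loses only a constant at each doubling. Section \ref{sec:end} completes the proof.

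\section{Explorations}\label{sec:expl}

\subsection{Definition of the splitting cost}

For finite $Q\subset E$, let $\omega\setminus Q$ be $\omega$ with the edges of $Q$ closed. Let $F_t(\omega)$ be the number of $t$-green clusters. We only use differences of $F_t$ between configurations that differ on finitely many edges, and these are well defined. The \emph{splitting cost} of $Q$ is
\[
s_t(Q)=\EE[F_t(\omega\setminus Q)-F_t(\omega)]=\sum_v\EE\bigl[\psi(|K_{\omega\setminus Q}(v)|)-\psi(|K_\omega(v)|)\bigr],
\]
where $\psi(r)=(1-e^{-r/t})/r$. All terms are nonnegative, and $s_t$ increases with $Q$.

An \emph{exploration} queries edges one at a time and almost surely stops. It may use earlier answers and auxiliary randomness, but not the labels. Given the set $Q$ of queried edges, the other edges keep their original law. So each $\psi(|K_{\omega\setminus Q}(v)|)$ has the same mean as if $Q$ were independent of $\omega$, and
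\begin{equation}\label{eq:adapt}
\PP\bigl(F_t(\omega\setminus Q)>F_t(\omega)\bigr)\le\EE[F_t(\omega\setminus Q)-F_t(\omega)]=\EE\,s_t(Q).
\end{equation}

\subsection{Bounding splits}

The next lemma is a block version of the two-arm bounds of Aizenman, Kesten and Newman \cite{AKN} and Hutchcroft \cite{Hloc}. The use of Cauchy-Schwarz is in the spirit of \cite{CCFS}.

\begin{lemma}\label{lem:split}
For all $r>0$,
\begin{equation}\label{eq:var}
\sum_v\Cov(\one_{o\in U_r},\one_{v\in U_r})\le Cr\theta_r .
\end{equation}
Moreover, if $1\le m\le t$ and $\theta_r\le\kappa\sqrt{t/r}$ for all $0<r\le t$, then every finite $A$ satisfies
\[
\EE\bigl[s_t(E(K(A)));\,A\nlra\GG_m\bigr]\le C\sqrt{\kappa|A|m/t}+Cm/t .
\]
\end{lemma}

\begin{proof}
For bounded increasing functions $f,g$ of $\omega$, let $\langle f,g\rangle=\int_\Gamma\Cov(f,g\circ\gamma)\,d\gamma$. The integrand is nonnegative. Averaging over F\o lner sets and applying Cauchy-Schwarz gives $\langle f,g\rangle^2\le\langle f,f\rangle\langle g,g\rangle$.

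For an integer $r\ge1$, let $I_{A,r}$ be the indicator of $|K(A)|\ge r$. We claim that
\begin{equation}\label{eq:ind}
\langle I_{A,r},I_{A,r}\rangle\le(\Delta+1)\,r\,|A|\,\EE I_{A,r}.
\end{equation}
By repeatedly cutting minimal branches from a spanning tree, divide each cluster with at least $r$ vertices into connected parts with between $r$ and $(\Delta+1)r$ vertices. Let each smaller cluster be a single part. If $|K(A)|\ge r$, this is witnessed by a union of parts that meet $A$ and have total size at most $(\Delta+1)r$. Unless $\gamma A$ meets this union, the events for $A$ and $\gamma A$ occur disjointly whenever both occur. The exceptional $\gamma$ have measure at most $(\Delta+1)r|A|$, so BK gives \eqref{eq:ind}. Taking $A=\{o\}$ gives \eqref{eq:var}.

Now let $f=-\psi(|K(o)|)$ and $g=1-e^{-|K(A)|/m}$. Up to an additive constant, $f$ is a nonnegative combination of the $I_{\{o\},r}$ with coefficients at most $C(t+r)^{-2}$. Similarly, $g$ is a combination of the $I_{A,r}$ with coefficients at most $m^{-1}e^{-(r-1)/m}$. Therefore
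\[
\langle f,g\rangle\le C\sum_r\frac{\sqrt{r\theta_r}}{(t+r)^2}\cdot\sqrt{m|A|}\le C\sqrt{\kappa|A|m/t}.
\]
Given $K(A)=Z$, the clusters outside $Z$ are those of an independent configuration with $E(Z)$ closed. Thus
\[
\langle f,g\rangle=\EE\Bigl[e^{-|Z|/m}\Bigl(s_t(E(Z))-\sum_{v\in Z}\bigl(\psi(1)-\psi(|K(v)|)\bigr)\Bigr)\Bigr].
\]
The inner sum is at most $|Z|^2/t^2$, so it contributes at most $C(m/t)^2$.
\end{proof}

Take $A=\{o\}$ and $m=\kappa=1$, and keep only the event that $o$ is isolated. This gives $s_t(\{e\})\le Ct^{-1/2}$ for each edge $e=\{o,o'\}$. Since $s_t(\{e\})=\frac p{1-p}h_t(\{o\},\{o'\})$, we recover the two-ghost inequality of \cite{Hloc}:
\begin{equation}\label{eq:ghost}
h_t(\{o\},\{o'\})\le Ct^{-1/2}.
\end{equation}

\subsection{Monotone explorations}

Let $J_t(A,B;Q)$ be the event that there are $a,a'\in\GG_t$ such that $a\lra A$ and $a'\lra B$ in $\omega$, but $a\nlra a'$ in $\omega\setminus Q$. Then $J_t(A,B;\emptyset)=D_t(A,B)$, and
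\begin{equation}\label{eq:J}
J_t(A,B;Q)\subset D_t(A,B)\cup\{F_t(\omega\setminus Q)>F_t(\omega)\}.
\end{equation}
Call a $[0,1]$-valued martingale $(v_i)$ adapted to an exploration \emph{monotone} if, at each step, the conditional mean of $v_{i+1}$ is at least as large when the queried edge is open as when it is closed. The following lemma is proved like the Harris inequality along a decision tree; compare \cite{Gl}.

\begin{lemma}\label{lem:online}
Let $(v_i)$ be a monotone martingale for an exploration that queries $Q$. Then
\[
\EE\bigl[v_\infty\one_{J_t(A,B;Q)}\bigr]\ge v_0\,h_t(A,B).
\]
This also holds in $G$ with finitely many edges deleted.
\end{lemma}

\begin{proof}
Let $Q_i$ be the set queried by time $i$, and let $j_i$ be the conditional probability of $J_t(A,B;Q_i)$ at that time. If $e$ is queried next, then $J_t(A,B;Q_i\cup\{e\})$ contains $J_t(A,B;Q_i)$ and is increasing in the state of $e$. Two increasing functions of one bit are positively correlated, so $v_ij_i$ is a submartingale.
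\end{proof}

We use two kinds of monotone martingale.

\smallskip\noindent\emph{The optimal exploration.}
Fix a finite family of allowed edge sets that is closed under taking subsets. Fix also a payoff $\pi(Q,\xi)\in[0,1]$ that is increasing in the set $\xi\subset Q$ of edges found open. Among explorations that stay within the family, choose one with maximal expected payoff. By backward induction, the optimal value from the state $(Q,\xi)$ is increasing in $\xi$. Along the optimal exploration it is therefore a monotone martingale, and it ends at $\pi$. Its initial value is at least the expected payoff of any allowed randomized exploration.

\smallskip\noindent\emph{The thinned exploration from $A$ at scale $m$.}
Let $\nu$ be the law of $\omega$ conditioned on $A\nlra\GG_m$. Its density is proportional to the decreasing function $e^{-|K(A)|/m}$. Start with $Z=A$. While some edge $e\in E(Z)$ is unqueried, query it. Let $p'\le p$ be the $\nu$-probability that $e$ is open, given that the edges accepted so far are open and those rejected so far are closed. If $e$ is open, accept it with probability $p'/p$ and add its endpoints to $Z$. In all other cases reject it.

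At the end, $Z\subset K(A)$ and $Q=E(Z)$. The configuration $\omega^\circ$ obtained by closing the rejected edges has law $\nu$, and in it $Z$ is the union of the clusters meeting $A$.

Van den Berg, H\"aggstr\"om and Kahn \cite[Theorem 1.3]{BHK} showed that, given that a vertex is not connected to some set, increasing functions of its open edge cluster are positively correlated. Apply this at each step, with the current $Z$ contracted to a vertex. It shows that the conditional probability of any increasing event of the final set of accepted edges is a monotone martingale.

\section{Seeds}\label{sec:seeds}

\subsection{Definition}

Fix $\delta=10^{-5}$. Given $n$ and $\varepsilon$, write $\theta=\theta_n$, and call a scale $r\ge1$ \emph{fatal} if
\[
\PP(r\le|K(o)|<2r)\ge\theta\,(r/n)^\varepsilon .
\]
The bulk of the paper proves the following.

\begin{proposition}\label{prop}
There is a numerical constant $\varepsilon>0$, and a constant $\lambda_0=\lambda_0(G)$, with the following property. Suppose that $n\ge\lambda_0m$ and that
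\begin{itemize}
\item[(H1)] $\theta_r\le2\theta\,(n/r)^\varepsilon$ for all $0<r\le n$;
\item[(H2)] $\theta_{2m}\le(1+\delta)\theta$;
\item[(H3)] $m$ is fatal, and for every $r\le m$ with $(n/r)^{160}<n$, some fatal $r'$ satisfies $(n/r)^{10}\le n/r'\le(n/r)^{160}$.
\end{itemize}
Then $\PP(n\le|K(o)|<2n)\le(m/n)^{1/200}\,\theta$.
\end{proposition}

Assume these hypotheses, and put $T=\delta n$. In this section the letter $m$ stands for any fatal scale no larger than the one in the proposition, and
\[
\Lambda=\Lambda(m)=(n/m)^\varepsilon,\qquad\ell=m^2/n .
\]
The symbol $O(1)$ denotes a numerical constant, independent of $G$ and $\varepsilon$. We choose $\varepsilon$ so small that each of the finitely many factors $\poly$ below is at most $(n/m)^{1/1000}$. We then choose $\lambda_0$ so large that $\Lambda$ exceeds every constant depending on $G$ that occurs.

\begin{definition}\label{def:seed}
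An \emph{$m$-seed} is a finite sequence $S=(u_1,\dots,u_M)$ of vertices, with repetitions allowed, such that
\begin{itemize}
\item[(S1)] $M\theta\ge\Lambda^{-800}$ and $\sum_{i\ne j}\PP(u_i,u_j\in U_\ell)\le M\theta$;
\item[(S2)] $h_{m/2}(S,S)\le m/n$;
\item[(S3)] $h_T(S,gS)\le\Lambda\sqrt{m/n}$ for all $g\in\Sigma$.
\end{itemize}
\end{definition}

Let $X=\#\{i:u_i\in U_\ell\}$. By Harris and (S1), $(M-1)\theta_\ell^2\le\theta$, so $M\theta_\ell\le2$ and $\EE X^2\le4$. By inclusion-exclusion, $S$ meets $U_n$ with probability at least $M\theta/2$.

By (H1), a vertex is connected to $\GG_m$ with probability at most
\[
\theta_\ell+m^{-1}\sum_{r\le\ell}\theta_r\le2\theta_\ell .
\]
This probability is also at most $1-(1-p_c)^\Delta/e$. Using Harris once more, we obtain
\begin{equation}\label{eq:basic}
M\theta\le2,\qquad q_T(S)\ge M\theta/3,\qquad\PP(S\nlra\GG_m)\ge c .
\end{equation}
Finally, apply Lemma \ref{lem:split} with $\kappa=2\theta\Lambda$. If $A$ is a union of at most three translates of $S$ and $m\le m'\le t\le n$, then
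\begin{equation}\label{eq:cost}
\EE\bigl[s_t(E(K(A)));\,A\nlra\GG_{m'}\bigr]\le\Lambda\sqrt{m'/t}.
\end{equation}

\subsection{Many translates see the same cluster}

\begin{lemma}\label{lem:cell}
Let $m$ be fatal, let $S$ be an $m$-seed, and let $m\le t\le T$. Then
\[
h_t(S,\gamma S)\le\poly(m/t)^{0.49}
\]
for all $\gamma$ in a set of measure at least $m/(\theta\poly)$.
\end{lemma}

\begin{proof}
Run the thinned exploration from $S$ at scale $m$. Let $A_\gamma$ be the event that some cluster of $\omega^\circ$ with at least $m$ vertices meets both $S$ and $\gamma S$. This is an increasing event of the accepted edges.

Suppose that $J_t(S,\gamma S;Q)$ holds, with witnesses $a,a'$. If $a'\lra S$, then $J:=J_t(S,S;Q)$ holds. Otherwise the cluster of $a'$ avoids $Z$, and is a cluster of $\omega^\circ$ too. Let $H_\gamma$ be the event that $\gamma S$ meets a $t$-green cluster of $\omega^\circ$ outside $Z$. Lemma \ref{lem:online} gives
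\begin{equation}\label{eq:cell}
\PP(A_\gamma)\,h_t(S,\gamma S)\le\PP(A_\gamma\cap J)+\PP(A_\gamma\cap H_\gamma).
\end{equation}
We integrate each term over $\gamma$.

\emph{The first term on the right.} We have $\int\one_{A_\gamma}d\gamma\le M|Z|$ and $\PP(|Z|\ge r)\le Ce^{-r/m}$. By \eqref{eq:J}, \eqref{eq:adapt}, \eqref{eq:cost} and (S2), $\PP(J)\le C\Lambda\sqrt{m/t}$. H\"older's inequality gives
\[
\int\PP(A_\gamma\cap J)\,d\gamma\le CMm\,\PP(J)^{0.99}\le\poly\frac m\theta\,(m/t)^{0.49}.
\]

\emph{The second term on the right.} Let $H$ be the event that, in $\omega$, the seed $S$ meets a $t$-green cluster and a different cluster with at least $m$ vertices. Given $\omega$ and $\GG_t$, the latter cluster is $(m/2)$-green with probability at least $1/2$. Hence $\PP(H)\le2m/n$ by (S2).

The density of $\nu$ is at most $Ce^{-|K|/m}$ for any cluster $K$ meeting $S$. Sum over the clusters $K$ of size at least $m$ that meet both seeds, and translate by $\gamma^{-1}$ to exchange the roles of the seeds. At most $X$ such clusters meet $S$, and each meets $\gamma S$ for a set of $\gamma$ of measure at most $M|K|$. Since $|K|e^{-|K|/m}\le m$,
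\[
\int\PP(A_\gamma\cap H_\gamma)\,d\gamma\le CMm\,\EE[X;H]\le C\frac m\theta\sqrt{m/n}.
\]

\emph{The total weight.} Let $Y_\gamma$ count the pairs $(i,j)$ such that $u_i$ and $\gamma u_j$ lie in a common cluster of $\omega$ with size in $[m,2m)$. Given the cluster of $u_i$, the rest of $S$ avoids $\GG_m$ with probability at least $c$, by \eqref{eq:basic}. As $m$ is fatal,
\[
\int\EE\bigl[e^{-|K(S)|/m}Y_\gamma\bigr]d\gamma\ge cM^2m\theta/\Lambda .
\]
Let $X_\gamma$ be the analogue of $X$ for $\gamma S$, so that $Y_\gamma\le XX_\gamma$. The event $\{X>R\}$ contributes at most $2Mm\,\EE[X;X>R]\le8Mm/R$ to this integral. By symmetry, so does $\{X_\gamma>R\}$. By (S1), a suitable $R=\poly$ makes these two contributions together at most half of the lower bound. Consequently
\[
I:=\int\PP(A_\gamma)\,d\gamma\ge\frac{cM^2m\theta}{\Lambda R^2}\ge\frac m{\theta\poly}.
\]

By \eqref{eq:cell}, the mean of $h_t(S,\gamma S)$ under the probability measure $I^{-1}\PP(A_\gamma)\,d\gamma$ is at most $\poly(m/t)^{0.49}$. The set on which it is at most twice its mean has Haar measure at least $I/2$.
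\end{proof}

\subsection{Seeds exist}

\begin{lemma}\label{lem:exist}
For every fatal scale $m'$ no larger than the one in Proposition \ref{prop}, there is an $m'$-seed.
\end{lemma}

\begin{proof}
If $(n/m')^{160}\ge n$, the single vertex $o$ is an $m'$-seed. Indeed, (H1) with $r=1$ gives (S1), condition (S2) is trivial, and (S3) follows from \eqref{eq:ghost}.

Otherwise (H3) provides a fatal $m$ with $(n/m')^{10}\le n/m\le(n/m')^{160}$. By induction there is an $m$-seed $S$. Below, $\Lambda$ and $\ell$ refer to $m$.

Apply Lemma \ref{lem:cell} with $t=m'/2$. It gives a set $W$, which we may take to have finite measure $|W|\ge m/(\theta\poly)$, such that
\[
h_T(S,\gamma S)\le h_t(S,\gamma S)\le\poly(m/n)^{0.44}\qquad\text{for }\gamma\in W .
\]
Choose $\gamma_1,\dots,\gamma_L$ independently and uniformly from $W$, and let $\widetilde S$ be the concatenation of the sequences $\gamma_iS$. Let $Y$ be the fraction of its terms that lie in $U_\ell$. Put $\bar\theta=2\theta\Lambda^2$, so that $\theta_\ell\le\bar\theta$ by (H1). Averaging also over the $\gamma_i$ and using \eqref{eq:var},
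\begin{equation}\label{eq:second}
\EE Y^2\le\theta_\ell^2+\frac{C\ell\theta_\ell}{|W|}+\frac4{LM^2}.
\end{equation}
Since $\ell/m=m/n$, this is at most $3\bar\theta^2$ for a suitable $L=\poly$.

Let $S'$ consist of $M'=\lceil\theta/(3\bar\theta^2)\rceil$ independent uniform terms of $\widetilde S$. Then $M'\theta\ge\Lambda^{-5}\ge\Lambda(m')^{-800}$. The expected sum over pairs in (S1) is at most $3\bar\theta^2M'(M'-1)\le M'\theta$ at level $\ell$, and hence also at the larger level $m'^2/n$. So some outcome satisfies (S1).

Every outcome satisfies (S2) and (S3). To see this, take a union bound over the $L^2$ pairs of translates and apply \eqref{eq:tri}, recalling that $1/q_T(S)\le\poly$. For (S2), pass from $\gamma_iS$ to $\gamma_jS$ through $S$. For (S3), pass from $\gamma_iS$ to $g\gamma_jS$ through $S$ and $gS$. In both cases the bound is
\[
\poly(m/n)^{0.44}\le(m/n)^{0.4}\le m'/n. \qedhere
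\]
\end{proof}

\section{Chains of seeds}\label{sec:chains}

Now let $m$ be the scale in Proposition \ref{prop}, and fix an $m$-seed $S$. We omit the subscript $T$: thus ``green'' means $T$-green, $h=h_T$, $s=s_T$, $F=F_T$ and $q=q_T(S)$. Recall that $1/q\le\poly$.

Put $m_1=\Lambda^2m$. By (H1), (H2) and \eqref{eq:basic},
\begin{equation}\label{eq:flat}
q_{m_1}(S)\le M\Bigl(\theta_{2m}+m_1^{-1}\sum_{r\le2m}\theta_r\Bigr)\le3M\theta\le9q .
\end{equation}
Let $u_Z(B)$ be the probability that $B\setminus Z$ is connected to $\GG_T$ without using vertices of $Z$. Define
\begin{equation}\label{eq:rho}
\rho(A,B)=\Cov(\one_{A\lra\GG_{m_1}},\one_{B\lra\GG_T})=\EE\bigl[q_T(B)-u_{K(A)}(B);\,A\nlra\GG_{m_1}\bigr].
\end{equation}
By Harris, $\rho(A\cup A',B)\le\rho(A,B)+\rho(A',B)$.

\subsection{Correlated seeds}

\begin{lemma}\label{lem:corr}
Let $(m/n)^{1/100}\le\beta\le1$. If $A$ and $B$ are translates of $S$ with $\rho(A,B)>\beta$, then
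\[
h(A,B)\le\poly\beta^{-3}\sqrt{m/n}.
\]
\end{lemma}

\begin{proof}
Run the thinned exploration from $A$ at scale $m_1$, obtaining $Z$. Then explore completely the clusters of $B\setminus Z$ in the graph with $Z$ removed, and call their union $Z'$. Altogether we have queried $E(Z\cup Z')$.

Let $\mathcal E$ be the event that $B\lra\GG_T$ but $Z'\cap\GG_T=\emptyset$. By \eqref{eq:rho}, $\PP(\mathcal E)=q-\EE u_Z(B)>\beta$. On $\mathcal E$, some vertex of $B$ lies in a green cluster and is joined to $A$ by queried open edges.

We claim that the splitting cost is usually small on $\mathcal E$. Let $m_2=\Lambda^4\beta^{-2}m_1\le T$. If $\mathcal E$ holds and $Z'$ meets $\GG_{m_2}$, then either $D_{m_2}(B,B)$ holds, or closing $E(Z)$ splits a cluster into two $m_2$-green ones. By (S2), \eqref{eq:adapt} and \eqref{eq:cost}, this has probability at most
\[
m/n+C\Lambda\sqrt{m_1/m_2}\le\beta/2 .
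\]
On the other hand, $Z\cup Z'$ is the union of the clusters of $A\cup B$ in $\omega^\circ$, whose density is at most $Ce^{-|Z|/m_2}$. So \eqref{eq:cost} gives
\[
\EE\bigl[s(E(Z\cup Z'));\,Z'\cap\GG_{m_2}=\emptyset\bigr]\le C\Lambda\sqrt{m_2/T}.
\]
Hence, for some $\sigma=\poly\beta^{-2}\sqrt{m/n}$, with probability at least $\beta/4$ both $\mathcal E$ and $s(E(Z\cup Z'))\le\sigma$ hold.

Now allow the edge sets $Q$ that satisfy $s(Q)\le\sigma$ and lie in a large finite ball. Let $N(\xi)$ be the union of the components of the graph $(V,\xi)$ that meet both $A$ and $B$. Define the payoff $\pi(Q,\xi)$ as the probability that $N(\xi)\lra\GG_T$, given that the open edges of $Q$ are exactly $\xi$. It is increasing in $\xi$. By the previous paragraph, the optimal exploration has value at least $\beta/5$. Lemma \ref{lem:online}, \eqref{eq:J} and \eqref{eq:adapt} give
\[
\tfrac\beta5\,h(A,B)\le\sigma+\EE\bigl[\pi\,\one_{D_T(A,B)}\bigr].
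\]
Apply Theorem \ref{thm:WY} given $(Q,\xi)$, with $N(\xi)$ as the middle set. The last expectation is then at most $3\,\PP(D_T(A,B),\,N(\xi)\lra\GG_T)$. On this event, $A$ or $B$ meets two green clusters. So the expectation is at most $6h(S,S)\le6m/n$.
\end{proof}

\subsection{Uncorrelated seeds}

Iterating \eqref{eq:tri} along a chain of $k$ seeds would cost a factor $q^{-\log_2k}$. For nearly independent seeds we pay only a fixed power of $k/q$.

\begin{lemma}\label{lem:chain}
Let $S_0,\dots,S_k$ be translates of $S$. Suppose that $h(S_i,S_j)\le\eta$ whenever $|i-j|\le1$, and that $\rho(S_i,S_j)\le(q/\Lambda k)^3$ whenever $i\ne j$. Then
\[
h(S_0,S_k)\le(\Lambda k/q)^{O(1)}\bigl(\eta+\sqrt{m/n}\bigr).
\]
\end{lemma}

\begin{proof}
Assume $k\ge2$. A \emph{piece at $i$} is a pair $\tau=(Q,\xi)$ of finite edge sets, with $\xi\subset Q$, such that each edge of $Q$ has an endpoint joined to $S_i$ by $\xi$. Let $N(\tau)$ be the set of vertices joined to $S_i$ by $\xi$, and let $\omega^\tau=(\omega\setminus Q)\cup\xi$. For a piece $\tau_i$ we write $Q_i$ and $N_i$. Put
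\[
\sigma=(\Lambda k/q)^3\sqrt{m_1/T}.
\]

\smallskip\noindent\emph{Step 1: nuclei.}
Let $R$ be a finite edge set. Explore the clusters of $S_z$ in $G\setminus R$, one edge at a time. For the current piece $(Q,\xi)$, with vertex set $N$, consider the two martingales
\[
f=\PP(N\lra\GG_{m_1}\text{ in }G\setminus Q),\qquad f'=\PP(N\lra\GG_T\text{ in }G\setminus(R\cup Q)).
\]
Stop as soon as $f\ge1/2$. If this happens, and $f'\ge1/144$ at that moment, call the piece a \emph{nucleus over $R$}. Say that $R$ \emph{blocks} $z$ if the initial value of $f'$ is less than $q/2$.

If $R$ does not block $z$, a nucleus is found with probability at least $q/4$. Indeed, by \eqref{eq:flat}, $f$ reaches $1/2$ with probability at most $18q$. So the stopped outcomes with $f'<1/144$ contribute at most $q/8$ to the mean of $f'$. If the exploration finishes with $f<1/2$, then $f'\le2(m_1/T)f$, so these outcomes contribute at most $q/8$ as well.

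Every nucleus has $1-f\ge c$. For a nucleus with $Q=\emptyset$ this is \eqref{eq:basic}. Otherwise $f$ was below $1/2$ before the last vertex was added, and we apply Harris.

\smallskip\noindent\emph{Step 2: good pairs.}
Bisect the integer interval $[0,k]$ repeatedly, down to intervals of length one. Attach pieces to the integers by the following random process. Start with the pieces at $0$ and $k$ that have $Q=\emptyset$. For an interval $[x,y]$ with midpoint $z$, let $\tau_z$ be a nucleus over $Q_x\cup Q_y$, drawn from the exploration of Step 1 conditioned to find one. Declare a \emph{failure}, and go no further inside $[x,y]$, if $Q_x\cup Q_y$ blocks $z$ or if $s(Q_x\cup Q_y\cup Q_z)>\sigma$.

We bound the probability of failure at a given interval. The sets $Q_x,Q_y,Q_z$ are disjoint, since each was grown avoiding the older ones. We may therefore run their explorations on a single configuration, and all other explorations on independent copies. It follows that the configuration obtained by imposing $\tau_x,\tau_y,\tau_z$ on a fresh $\omega$ has density at most $(4/q)^3$ with respect to $\PP$.

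Let $A=S_x\cup S_y\cup S_z$. By Step 1 and Harris, given the three pieces, this configuration has $A\nlra\GG_{m_1}$ with probability at least $c$. Also $Q_x\cup Q_y\cup Q_z\subset E(K(A))$. So by \eqref{eq:cost}, the second kind of failure has probability at most
\[
Cq^{-3}\Lambda\sqrt{m_1/T}/\sigma .
\]
The same argument for the two pieces $\tau_x,\tau_y$, together with \eqref{eq:rho}, bounds the probability of blocking by $Cq^{-3}\rho(S_x\cup S_y,S_z)$. Summing over the fewer than $k$ intervals, the probability of any failure is at most $1/(4k)$.

For an interval $[x,y]$ at depth $d$, call $(\tau_x,\tau_y)$ a \emph{good pair} if, starting from it, the probability of a failure in $[x,y]$ or its subintervals is at most $2^d/(4k)$. The initial pair is good. An interval of length at least two has $2^d<k$. So Markov's inequality shows that, for a good pair on such an interval, the exploration of Step 1 finds with probability at least $q/8$ a nucleus $\tau_z$ such that
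\begin{equation}\label{eq:good}
s(Q_x\cup Q_y\cup Q_z)\le\sigma,\qquad(\tau_x,\tau_z)\text{ and }(\tau_z,\tau_y)\text{ are good pairs}.
\end{equation}

\smallskip\noindent\emph{Step 3: one bisection.}
Say that $(Q,\xi)$ \emph{covers} $(Q,\xi')$ if $\xi\supset\xi'$. A cover of a piece is again a piece. Write $h^R$ for $h$ computed in $G\setminus R$. When the edges of $R'\setminus R$ are restored, two distinct green clusters either stay distinct or reduce $F$. Hence
\begin{equation}\label{eq:restore}
h^{R'}(A,B)\le h^R(A,B)+s(R')\qquad\text{for }R\subset R'.
\end{equation}
For pieces $\tau_i$ and $\tau_j$, define
\[
e(\tau_i,\tau_j)=h^{Q_i\cup Q_j}(N_i,N_j),
\]
\[
b(\tau_i)=\EE[F(\omega\setminus Q_i)-F(\omega^{\tau_i})]+\sum_{|j-i|\le1}\PP\bigl(\omega^{\tau_i}\in D_T(S_i,S_j)\bigr).
\]
Note that $e(\tau_i,\tau_i)\le b(\tau_i)$.

Suppose that $\tau_x,\tau_y$ cover a good pair on an interval of length at least two. Use the optimal exploration in $G\setminus(Q_x\cup Q_y)$, with payoff $1$ for covering a nucleus that satisfies \eqref{eq:good} for that good pair, and payoff $0$ otherwise. The allowed sets are the subsets of the edge sets of a large finite collection of these nuclei. The probability of success is at least $v:=q/10$, and the queried set $Q_z$ always satisfies $s(Q_x\cup Q_y\cup Q_z)\le\sigma$. Write $\EE^*$ for expectation given success, $\tau_z$ for the piece found, and $R=Q_x\cup Q_y\cup Q_z$.

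Apply Lemma \ref{lem:online} in $G\setminus(Q_x\cup Q_y)$ to the sets $N_x$ and $N_y$. An open path that uses an edge of $Q_z$ visits $N_z$. Therefore
\[
e(\tau_x,\tau_y)\le\EE^*\,h^R(N_x\cup N_z,\,N_y\cup N_z).
\]
In $G\setminus R$, the set $N_z$ meets a green cluster with probability at least $1/144$. Apply \eqref{eq:tri} in that graph with middle set $N_z$, and then apply \eqref{eq:restore}. This gives
\begin{equation}\label{eq:step}
e(\tau_x,\tau_y)\le432\,\EE^*\bigl[e(\tau_x,\tau_z)+e(\tau_z,\tau_y)+2b(\tau_z)+4\sigma\bigr].
\end{equation}

Running the same exploration on a fresh $\omega$ and using \eqref{eq:adapt}, we get
\begin{equation}\label{eq:b}
\EE^*b(\tau_z)\le(\sigma+3\eta)/v .
\end{equation}
If $z=x+1$, run it on $\omega^{\tau_x}$ instead. Suppose that it succeeds and that distinct green clusters of $\omega\setminus(Q_x\cup Q_z)$ meet $N_x$ and $N_z$. Then either $\omega^{\tau_x}\in D_T(S_x,S_z)$, or $F(\omega\setminus(Q_x\cup Q_z))>F(\omega^{\tau_x})$. By \eqref{eq:adapt} in the graph $G\setminus Q_x$, it follows that
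\begin{equation}\label{eq:leaf}
\EE^*e(\tau_x,\tau_z)\le(b(\tau_x)+\sigma)/v .
\end{equation}
The case $z=y-1$ is symmetric.

\smallskip\noindent\emph{Step 4: iteration.}
By \eqref{eq:step}, \eqref{eq:b}, \eqref{eq:leaf} and induction on $j$, there is a numerical constant $C_1$ such that
\[
e(\tau_x,\tau_y)\le\frac{C_1^{\,j}}v\Bigl(b(\tau_x)+b(\tau_y)+\frac{\sigma+\eta}v\Bigr)
\]
whenever $2\le y-x\le2^j$ and $\tau_x,\tau_y$ cover a good pair. For the initial pair, $e=h(S_0,S_k)$ and $b\le3\eta$. Take $j=\lceil\log_2k\rceil$.
\end{proof}

\section{Clusters are small}\label{sec:end}

\subsection{Long plateaus do not end}

\begin{proof}[Proof of Proposition \ref{prop}]
Keep the notation of Section \ref{sec:chains}, and let $\lambda=n/m$.

Lemma \ref{lem:cell} with $t=T$ gives a set $W_0$ of measure at least $m/(\theta\poly)$. By Lemma \ref{lem:growth}, we can fix $k=\poly$ such that $|W^k|\ge\Lambda m/\theta$ for every compact open symmetric $W\supset W_0\cup\Sigma$. Put $\beta=(q/\Lambda(2k+1))^3$. Choose $\eta=\poly\lambda^{-0.49}$ at least as large as the bounds in (S3), Lemma \ref{lem:cell} and Lemma \ref{lem:corr}, and let
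\[
W=\{\gamma:h(S,\gamma S)\le\eta\}.
\]
This set is symmetric and open, and it contains $W_0\cup\Sigma$. It is compact, because $h(S,\gamma S)\to q^2>\eta$ as $\gamma\to\infty$. By Lemma \ref{lem:corr}, $\rho(\gamma S,\gamma'S)\le\beta$ whenever $\gamma^{-1}\gamma'\notin W$.

We claim that
\begin{equation}\label{eq:far}
h(S,\gamma S)\le\poly\lambda^{-0.49}\qquad\text{for all }\gamma\in W^{2k+1}.
\end{equation}
For $\gamma\in W^3$ this follows from \eqref{eq:tri}. Otherwise, take a shortest path from the identity to $\gamma$ with steps in $W$. Keep a subsequence of its points that includes both ends and has gaps of two or three steps. No two kept points differ by an element of $W$, while consecutive ones differ by an element of $W^3$. Lemma \ref{lem:chain} now gives \eqref{eq:far}.

\smallskip\noindent\emph{A set that is nearly always green.}
Let $S^*$ be the concatenation of $L$ translates $\gamma_iS$, with the $\gamma_i$ independent and uniform in $W^k$. Repeat the computation \eqref{eq:second} with $2m$ in place of $\ell$, and use (H2). For a suitable $L=\poly$, we can fix the $\gamma_i$ so that the fraction $X^*$ of terms of $S^*$ in $U_n$ satisfies
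\[
\EE(X^*)^2\le(1+\delta)^3\theta^2 .
\]
Since $\EE X^*=\theta$, the second moment method gives
\[
q_T(S^*)\ge(1-e^{-1/\delta})(1+\delta)^{-3}\ge1-4\delta .
\]
Let $H(r)=\sup_{\gamma\in W^r}h(S^*,\gamma S^*)$. By \eqref{eq:far} and a union bound, $H(1)\le\poly\lambda^{-0.49}$. By the first inequality in \eqref{eq:tri}, $H(2r)\le2.1\,H(r)$. Take $r=\lceil\lambda^{0.4}\rceil$ and $B=W^r$. Since $\log_22.1<1.08$, we obtain the first bound below, and Lemma \ref{lem:growth} gives the second:
\begin{equation}\label{eq:final}
H(2r)\le\lambda^{-0.05},\qquad|B|\ge\lambda^{0.19}\,n/\theta .
\end{equation}

\smallskip\noindent\emph{Counting pairs.}
Let $w=\PP(n\le|K(o)|<2n)$ and $R=\lambda^{0.01}$. Let $Y_\gamma$ be the fraction of terms of $\gamma S^*$ that lie in clusters with size in $[n,2n)$, except that we set $Y_\gamma=0$ if the fraction in $U_n$ exceeds $R\theta$. Then $Y_\gamma\le R\theta$ and $\EE Y_\gamma\ge w-2\theta/R$.

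Average $\EE Y_\gamma Y_{\gamma'}$ over $\gamma,\gamma'\in B$. Pairs of terms in the same cluster contribute at most $2n\theta/|B|$. Two distinct clusters of size at least $n$ are both green with probability at least $1/2$, so the other pairs contribute at most $2R^2\theta^2H(2r)$. By Jensen's inequality and \eqref{eq:final},
\[
(w-2\theta/R)_+^2\le2\lambda^{-0.19}\theta^2+2\lambda^{-0.03}\theta^2 .
\]
Hence $w\le\lambda^{-1/200}\theta$ when $\lambda_0$ is large.
\end{proof}

\subsection{Finding a plateau}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f(i)=-\log\theta_{2^i}$. This function is nondecreasing, $f(0)=0$, and $f(i)\to\infty$ because $p<p_c$. Put
\[
\delta_1=\min\{\delta/4,\,-\log\PP_{p_c}(|K(o)|\ge2)\}>0 .
\]
Define $i_0=0$ and $i_{j+1}=\min\{i:f(i)\ge f(i_j)+\delta_1\}$, and let $g_j=i_{j+1}-i_j$. Note that $i_1=1$. For a small $\alpha=\alpha(G)>0$, set
\[
\Psi(j)=\alpha(i_{j+1}+g_j)-f(i_j).
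\]
It suffices to show that $\Psi(j)\le\Psi(0)=2\alpha$ for all $j$. Indeed, this gives $f(i)\ge\alpha(i-2)$ for all $i$, uniformly in $p\in[p_c/2,p_c)$. The theorem then follows by letting $p\uparrow p_c$, since each $\theta_r$ is continuous in $p$.

Suppose instead that $j$ is the first index with $\Psi(j)>\Psi(0)$. For $l<j$ we have $\Psi(j)>\Psi(l)$ and $g_j\le i_{j+1}-i_{l+1}$. Hence
\begin{equation}\label{eq:record}
g_l<2(i_{j+1}-i_{l+1}),\qquad f(i_j)-f(i_l)<2\alpha(i_{j+1}-i_{l+1}).
\end{equation}
Taking $l=j-1$ shows that $g_j>\delta_1/(2\alpha)$. So $g_j$ is as large as we wish when $\alpha$ is small.

Call $i\in[i_l,i_{l+1})$ \emph{steep} if $f(i+1)-f(i)\ge\delta_1/(2g_l)$. Each such interval contains a steep index, and its non-steep indices together increase $f$ by at most $\delta_1/2$. Let $m=2^{i_*}$, where $i_*$ is the last steep index in $[i_{j-1},i_j)$, and let $N_0=i_{j+1}-1$.

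We check the hypotheses of Proposition \ref{prop} for $n=2^N$, whenever
\begin{equation}\label{eq:induct}
N\ge N_0\qquad\text{and}\qquad f(N)\le f(N_0)+\delta_1 .
\end{equation}
First, $n/m\ge2^{g_j}\ge\lambda_0$. Next, $f(N)-f(i_*+1)\le3\delta_1$, which gives (H2). By \eqref{eq:record}, $f(N)-f(i)\le2\delta_1+2\alpha(N-i)$ for all $i\le N$, which gives (H1).

For (H3), write $d(i)=N-i$. For $l<j$, \eqref{eq:record} gives $g_l\le3d(i_{l+1})$, and so $d(i_l)\le4d(i_{l+1})$. Every steep $i<i_j$ therefore satisfies
\[
\PP(2^i\le|K(o)|<2^{i+1})\ge\frac{\delta_1\theta_n}{12\,d(i)}\ge2^{-\varepsilon d(i)}\theta_n,
\]
where the last step uses $d(i)\ge g_j$. So $2^i$ is fatal, and in particular $m$ is fatal.

Now let $r\le m$ and $x=\log_2(n/r)$, with $160x<N$. Take the largest $l$ with $d(i_l)\ge10x$. Then $l<j$ and $d(i_l)<40x<N$, so $l\ge1$. A steep index $i\in[i_{l-1},i_l)$ has $10x\le d(i)\le160x$. This proves (H3).

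Thus \eqref{eq:induct} implies $\theta_{2n}\ge(1-(m/n)^{1/200})\theta_n$. For small $\alpha$, the product of these factors over all $N\ge N_0$ is at least $e^{-\delta_1}$. By induction, \eqref{eq:induct} holds for every $N\ge N_0$. This contradicts $f(N)\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is immediate.

For (2), we may assume $p\le(1+p_c)/2$. The event $\{|K(o)|\ge n\}$ is decided by at most $\Delta n$ queries. The relative entropy between the laws of the answers at $p$ and at $p_c$ is therefore at most $Cn(p-p_c)^2$. Pinsker's inequality gives
\[
\PP_p(|K(o)|=\infty)\le Cn^{-c}+C(p-p_c)\sqrt n,
\]
and we take $n=\lceil1/(p-p_c)\rceil$.

Part (3) follows from \cite[Theorem 1.1]{Hexp}. That theorem states that, on a transitive graph, a critical tail bound $Cn^{-1/b}$ with $b>1$ implies $\EE_p|K(o)|\le C'(p_c-p)^{1-b}$.
\end{proof}

The argument does not reach quadratic growth. In \eqref{eq:final}, the number of steps is limited to just under $\sqrt\lambda$, and we need $|W^r|/|W|$ to exceed $\lambda$. The exponent we obtain is also very small and depends on $G$. On non-amenable graphs the true exponent is $1/2$ by \cite{OAI2}, and it is expected to be $1/2$ whenever the growth degree exceeds six.

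\end{document}
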